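\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\conn}{^\circ}
\newcommand{\sep}{^{\mathrm{sep}}}
\newcommand{\inv}{^{-1}}
\newcommand{\cgp}[1]{{}^{c}{#1}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\br}{br}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
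\newtheorem{rem}[equation]{Remark}

\title{Fixed points of $\ell$-groups and functoriality modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a finite $\ell$-group acts on a connected reductive group $G$ over a field of characteristic different from $\ell$, and let $H$ be the connected part of the group of fixed points. We construct a homomorphism from the $L$-group of $H$ to that of $G$, both taken in characteristic $\ell$ and twisted by the cyclotomic character. It extends the conorm map of Adler and Lansky, and it induces the Brauer homomorphism of Treumann and Venkatesh on spherical Hecke algebras. There is no restriction on $G$ or $\ell$, and the construction does not proceed by classification.

It follows that every system of Hecke eigenvalues in the mod $\ell$ cohomology of $H$ over a number field has a functorial lift to $G$. As an application, we attach Galois representations to the mod $\ell$ cohomology of $\GL_n$ over every number field obtained from a totally real or CM field by repeatedly extracting $\ell$th roots.
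\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Fix a prime $\ell$, an algebraic closure $\Lambda$ of $\Fl$, and a field $k$ of characteristic different from $\ell$. Suppose that a finite group $\Gamma$ acts by $k$-automorphisms on a connected reductive $k$-group $G$, and put $H=(G^\Gamma)\conn$.

When $\Gamma$ preserves a Borel-torus pair $(B,T)$, Adler and Lansky \cite{AL1} dualize the norm map $T\to(T^\Gamma)\conn$. They use the resulting \emph{conorm} to lift semisimple classes from the dual group of $H$ to that of $G$. This lifting resembles Langlands functoriality, but in general no homomorphism of dual groups induces it. Treumann and Venkatesh \cite{TV} found that the missing homomorphism often exists if $\Gamma$ has order $\ell$ and the dual groups are taken over $\Lambda$, and they raised the problem of constructing it in general. We solve this problem and draw two consequences.
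\begin{enumerate}[(A)]
\item The homomorphism exists for every $G$ and every finite $\ell$-group $\Gamma$.
\item Over a number field, mod $\ell$ cohomological automorphic forms lift along it.
\item One can attach mod $\ell$ Galois representations to the cohomology of $\GL_n$ over many number fields that are neither totally real nor CM.
\end{enumerate}

To state these results, let $\hat G$ be the dual group of $G$ over $\Lambda$, with pinning $(\hat B,\hat T,\{x_i\}_{i\in I})$. We identify $\hat G$ with its group of $\Lambda$-points. Let $\varepsilon\colon\Gal(k)\to\Fl^\times$ be the cyclotomic character. We let $\gamma\in\Gal(k)$ act on $\hat T$ and $I$ in the usual way, and on $\hat G$ by the rule
\[
\gamma(x_i(u))=x_{\gamma i}(\varepsilon(\gamma)u).
\]
Put $\cgp G=\hat G\rtimes\Gal(k)$. This is a version of the $C$-group of \cite{BG}. It is often isomorphic to the usual $L$-group, but the twist cannot be omitted in general (see \S\ref{sec:remarks}).

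Suppose that $k$ is a nonarchimedean local field with ring of integers $\cO$ and residual characteristic $p\ne\ell$, and let $\Fr\in\Gal(k)$ be an arithmetic Frobenius element. We call the action \emph{unramified} if $G$ is given with a reductive $\cO$-model on which $\Gamma$ acts. If $\Gamma$ is an $\ell$-group, then $H$ inherits a reductive model, closed in that of $G$ (\cite[Propositions A.8.10 and A.8.12]{CGP}, \cite[Proposition 3.1.3]{Con}). Let $\cH(G)$ be the commutative algebra of compactly supported $\Fl$-valued functions on $G(\cO)\backslash G(k)/G(\cO)$. The Satake isomorphism attaches to $f\in\cH(G)$ a regular function $\hat f$ on $\hat G\rtimes\Fr$, invariant under conjugation by $\hat G$. Following \cite{TV}, define
\[
\br(f)=\Bigl(\prod_{\sigma\in\Gamma}\sigma f\Bigr)\Big|_{H(k)}\in\cH(H),
\]
where the product is convolution.

\begin{thm}
\label{thm:dual}
Suppose that $\Gamma$ is an $\ell$-group. There is an injective homomorphism $\psi\colon\cgp H\to\cgp G$ over $\Gal(k)$, algebraic on $\hat H$ and continuous on $\Gal(k)$, whose formation commutes with extension of $k$, and which has the following properties.
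\begin{enumerate}[\upshape(a)]
\item If $\Gamma$ preserves a Borel-torus pair over $k\sep$, then the restriction of $\psi$ to the maximal torus of $\hat H$ is $\hat G$-conjugate to the conorm.
\item If $k$ is a local field as above and the action is unramified, then $\hat f\circ\psi=\widehat{\br(f)}$ on $\hat H\rtimes\Fr$ for every $f\in\cH(G)$.
\end{enumerate}
\end{thm}

Now suppose that $k$ is a number field. Let $\Sigma$ be a finite set of finite places, containing those above $\ell$, such that $G$ has a reductive model with $\Gamma$-action over the $\Sigma$-integers. Consider the manifolds
\[
Y_G(K)=G(k)\backslash G(\A)/K_\infty K,\qquad K=K_\Sigma\times\prod_{v\notin\Sigma}G(\cO_v).
\]
Here $K_\infty$ is a maximal compact subgroup of $G(k\otimes\R)$, and $K_\Sigma$ is a product of torsion-free compact open subgroups of the groups $G(k_v)$, $v\in\Sigma$. We call a family $s=(s_v)_{v\notin\Sigma}$ of elements $s_v\in\hat G\rtimes\Fr_v$ \emph{cohomological} if, for some $K_\Sigma$, there is a nonzero class in $H^*(Y_G(K),\Lambda)$ on which $f$ acts by $\hat f(s_v)$ for all $v\notin\Sigma$ and $f\in\cH(G_{k_v})$.

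\begin{thm}
\label{thm:global}
Suppose that $\Gamma$ is an $\ell$-group. If $s$ is cohomological for $H$, then $\psi(s)$ is cohomological for $G$.
\end{thm}

We identify $\cgp{\GL_n}$ with $\GL_n(\Lambda)\times\Gal(k)$ by means of the cocharacter $u\mapsto\mathrm{diag}(u^{n-1},\dots,u,1)$, composed with $\varepsilon$. A cohomological family for $\GL_n$ then consists of matrices $s_v$ with characteristic polynomials
\[
\sum_{j=0}^n(-1)^jq_v^{j(j-1)/2}\,t_{v,j}\,X^{n-j},
\]
where the $t_{v,j}$ are the eigenvalues of the standard Hecke operators.

\begin{thm}
\label{thm:galois}
Let $F_0\subseteq F_1\subseteq\dots\subseteq F_r=E$ be number fields such that $F_0$ is totally real or CM, and $F_j=F_{j-1}(\theta_j)$ with $\theta_j^\ell\in F_{j-1}$ for each $j$. Let $s$ be a cohomological family for $\GL_n$ over $E$. Then there is a continuous semisimple representation $\rho\colon\Gal(E)\to\GL_n(\Lambda)$ such that, for all but finitely many places $w$, it is unramified at $w$, and $\rho(\Fr_w)$ has the same characteristic polynomial as $s_w$.
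\end{thm}

For example, one can take $\ell=3$ and $E=\Q(\sqrt[3]{2})$, or $\ell=2$ and $E$ any tower of quadratic extensions of $\Q$. By Kummer theory, one can take for $E$ any Galois $\ell$-extension of a CM field containing the $\ell$th roots of unity. We prove all three theorems in \S\ref{sec:proofs}.

Several cases of these results were known. For $\Gamma$ of order $\ell$, Treumann and Venkatesh \cite{TV} construct $\psi$ by classification when $G$ is simply connected and $H$ is semisimple, apart from three cases in type $E_6$, and they deduce the corresponding cases of Theorem~\ref{thm:global}. Our deduction of Theorem~\ref{thm:global} from Theorem~\ref{thm:dual} adapts their argument, which has an antecedent in work of Ash \cite{Ash}. Over local fields, Feng \cite{Feng} constructs a dual homomorphism by means of parity sheaves, provided that $\ell$ exceeds a bound depending on the root systems of $G$ and $H$ (for $E_8$, the bound is $31$). Under that hypothesis he also treats ramified representations, which we do not. Related results for finite reductive groups are due to Cotner \cite{Cot}. The case $E=F_0$ of Theorem~\ref{thm:galois} is a theorem of Scholze \cite{Sch}, which we use as an input. We are not aware of an earlier statement of the general case.

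The cocycle in \S\ref{sec:dual} has the shape of the splitting invariant of Langlands and Shelstad \cite[\S2]{LS}. What makes it available in the dual group is that the logarithms of the eigenvalues of an automorphism of order $\ell$ are $a$-data with values in $\Fl$. Lemma~\ref{lem:principal} is modeled on Kottwitz's comparison of the splitting invariant with the Kostant section \cite{Kot}. The coadjoint stabilizers in Lemma~\ref{lem:isogeny} go back to \cite{KW}. Twisting by characters to separate a Galois representation into pieces, as we do for Theorem~\ref{thm:galois}, is familiar from \cite{HLTT} and \cite{Sch}.

\section{Root data of fixed-point groups}
\label{sec:roots}

In this section and the next, $\Gamma$ has order $\ell$ and generator $\sigma$. The action need not be faithful. Fix a primitive $\ell$th root of unity $\zeta\in k\sep$.

By \cite[\S\S7--8]{St} (see also \cite[Proposition 3.5]{AL1}), the group $H$ is reductive. Moreover, if $(B_H,S)$ is a Borel-torus pair in $H$ over $k\sep$, then $T=Z_G(S)$ is a maximal torus of $G$ contained in a $\sigma$-stable Borel subgroup, and $S=(T^\sigma)\conn$. Fix such a pair, and let $\Psi=(X^*,\Phi,X_*,\Phi^\vee)$ be the root datum of $(G,T)$. Then $X_*(S)=X_*^\sigma$. Write $N=1+\sigma+\dots+\sigma^{\ell-1}$.

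We recall the following facts from \cite[\S2]{AL2} and \cite[\S8]{St}. The restrictions to $S$ of the roots in $\Phi$ form a root system, which may be nonreduced. The fibers of the restriction map are the $\sigma$-orbits. An orbit consists of pairwise orthogonal roots unless $\ell=2$ and it has the form $\{\alpha,\sigma\alpha\}$ with $\alpha+\sigma\alpha\in\Phi$. This exception is the only way in which twice a restricted root can be a restricted root.

\begin{lem}
\label{lem:roots}
Let $O$ be the orbit of $\alpha\in\Phi$, and let $b=\alpha|_S$. Then $b$ is a root of $H$ in exactly the following cases, and its coroot is as indicated.
\begin{enumerate}[\upshape(i)]
\item $O=\{\alpha\}$, and $\sigma$ acts trivially on the root space of $\alpha$. Here $b^\vee=\alpha^\vee$.
\item $O$ consists of $\ell$ pairwise orthogonal roots. Here $b^\vee=N\alpha^\vee$.
\item $\ell=2$ and $\alpha+\sigma\alpha\in\Phi$. Here $b^\vee=2N\alpha^\vee$.
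\end{enumerate}
\end{lem}

\begin{proof}
Since $\ell$ is invertible in $k$, we have $\Lie(H)=\Lie(G)^\sigma$. The $b$-weight space of $\Lie(G)$ is the sum of the root spaces indexed by $O$. If $|O|=\ell$, it is the regular representation of $\Gamma$, and so contains a fixed line. This gives the list.

The coroot $b^\vee$ takes values in the derived group of the centralizer of $(\ker b)\conn$ in $G$. It is therefore a $\sigma$-fixed vector in the span of the coroots of the elements of $O$, hence a multiple of $N\alpha^\vee$. The equation $\langle b,b^\vee\rangle=2$ determines the multiple.
\end{proof}

\begin{notation}
For a root $b$ of $H$, let $O_b$ be the orbit restricting to $b$. Put $\Xi_b=O_b$ in cases \textup{(i)} and \textup{(ii)}, and $\Xi_b=\{\alpha+\sigma\alpha\}$ in case \textup{(iii)}. Put $q_b=\ell$ in case \textup{(i)}, and $q_b=1$ otherwise. Let $\Phi_0$ be the union of all of the sets $O_b$ and $\Xi_b$, and let $\Phi_0^+$ be the union of those for which $b$ is positive. Put $\Phi_1=\Phi\smallsetminus\Phi_0$.
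\end{notation}

Thus each root in $\Phi_1$ is fixed by $\sigma$, and $\sigma$ acts nontrivially on its root space. By Lemma~\ref{lem:roots}, for $\xi\in\Xi_b$ and $\alpha\in O_b$ we have
\begin{equation}
\label{eq:morphism}
N\xi^\vee=q_b\,b^\vee,\qquad N\alpha=q_b\sum_{\xi'\in\Xi_b}\xi'.
\end{equation}

\begin{lem}
\label{lem:a}
There is a $\sigma$-invariant homomorphism $a\colon\Z\Phi\to\Fl$ with the following property. If $\alpha$ is a $\sigma$-fixed root that is not of the form $\beta+\sigma\beta$ with $\beta\in\Phi$, then $\sigma$ acts on its root space by $\zeta^{a(\alpha)}$.
\end{lem}

\begin{proof}
We may assume that $G$ is adjoint. Choose a $\sigma$-stable base of $\Phi$. Since $\sigma^\ell=1$, we can choose a pinning such that $\sigma$ permutes the root vectors of those simple roots that it does not fix. Then $\sigma=\Int(t)\circ\tau$, where $\tau$ preserves the pinning, and $t\in T$ is $\tau$-fixed with $t^\ell=1$. The automorphism $\tau$ acts trivially on the root spaces in question \cite[\S8.2]{St}. So we may define $a$ by $\chi(t)=\zeta^{a(\chi)}$.
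\end{proof}

In particular, $a$ does not vanish on any root in $\Phi_1$. It does vanish on $\sum_{\xi\in\Xi_b}\xi$ for every root $b$ of $H$. This follows from Lemma~\ref{lem:a} in case (i), and from $a\circ N=\ell a=0$ in the other cases.

For $\gamma\in\Gal(k)$, choose $h\in H(k\sep)$ such that $\Int(h)\circ\gamma$ preserves $(B_H,S)$. It then preserves $T$, and its effect on $\Psi$ does not depend on $h$. We obtain an action of $\Gal(k)\times\Gamma$ on $\Psi$ of the kind studied in \cite{AL2}. It preserves $\Phi_0^+$, but $\Gal(k)$ need not preserve any positive system in $\Phi$. Since $\Int(h)\circ\gamma$ is $\gamma$-semilinear and commutes with $\sigma$, we have
\begin{equation}
\label{eq:a-galois}
a(\gamma\alpha)=\varepsilon(\gamma)\,a(\alpha)\qquad(\alpha\in\Phi_1).
\end{equation}

Let $\cC$ be the set of positive systems in $\Phi$ that contain $\Phi_0^+$. It is nonempty, since a generic $B_H$-dominant vector in $X_*(S)\otimes\R$ defines a member. It is stable under $\Gal(k)$. Each member is $\sigma$-stable, because $\sigma$ fixes $\Phi_1$ pointwise. If $b$ is a simple root of $H$, we say that $C\in\cC$ is \emph{adapted} to $b$ if all of the roots in $O_b$ are simple for $C$.

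\begin{lem}
\label{lem:adapted}
For each simple root $b$ of $H$, some $C\in\cC$ is adapted to $b$.
\end{lem}

\begin{proof}
Let $v_0$ be a generic point on the wall $b=0$ of the $B_H$-dominant chamber in $X_*(S)\otimes\R$. Let $C\in\cC$ be defined by a nearby point inside that chamber. The roots vanishing at $v_0$ form a standard Levi subsystem for $C$, whose set of positive roots is $O_b\cup\Xi_b$. The simple roots of this subsystem are the elements of $O_b$.
\end{proof}

\section{Positive systems and homomorphisms of dual groups}
\label{sec:dual}

For $i\in I$, let $\hat\alpha_i$ and $s_i$ be the corresponding simple root of $\hat G$ and its reflection. The pinning gives a homomorphism $\SL_2\to\hat G$ under which $x_i(u)$ is the image of an upper triangular elementary matrix. Let $y_i(u)$ be the image of the transposed matrix. For $u\ne0$, put
\[
n_i(u)=y_i(-u\inv)\,x_i(u)\,y_i(-u\inv).
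\]
Then $n_i(u)=\hat\alpha_i^\vee(u)\,n_i(1)$, and $n_i(-u)=n_i(u)\inv$. For $\gamma\in\Gal(k)$, we have $\gamma(n_i(u))=n_{\gamma i}(\varepsilon(\gamma)u)$.

We use two properties of the Tits section \cite[\S9.3]{Spr}. If $w=s_{i_1}\cdots s_{i_r}$ is a reduced expression, then $n(w)=n_{i_1}(1)\cdots n_{i_r}(1)$ depends only on $w$. If $w\hat\alpha_{i'}=\hat\alpha_i$, then $n(w)x_{i'}(u)n(w)\inv=x_i(u)$.

Each positive system $C\subset\Phi$ identifies $\Psi$ with the dual of the root datum of $(\hat G,\hat T)$. We write $\iota_C$ for each of the resulting isomorphisms
\[
X^*\to X_*(\hat T),\qquad X_*\to X^*(\hat T),\qquad\Hom(X_*,\Lambda^\times)\to\hat T.
\]
In particular, the simple roots for $C$ are labeled by $I$. The definition of the Galois action on $\hat T$ gives $\iota_{\gamma C}\circ\gamma=\gamma\circ\iota_C$.

Suppose that $C,C'\in\cC$. Then $C\smallsetminus C'\subseteq\Phi_1$, so we may define
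\begin{equation}
\label{eq:m}
m(C,C')=\Bigl(\prod_{\beta\in C\smallsetminus C'}\iota_C(\beta)\bigl(a(\beta)\bigr)\Bigr)\cdot n(\iota_C\iota_{C'}\inv).
\end{equation}
This element normalizes $\hat T$, and $\Int(m(C,C'))\circ\iota_{C'}=\iota_C$. If $C\smallsetminus C'$ consists of a single root $\beta$, with label $i$, then $\iota_{C'}=s_i\iota_C$ and $m(C,C')=n_i(a(\beta))$.

Let $\hat\sigma$ be the pinned automorphism of $\hat G$ determined by $\sigma$. Thus $\iota_C\circ\sigma=\hat\sigma\circ\iota_C$ for all $C\in\cC$.

\begin{lem}
\label{lem:cocycle}
For $C,C',C''\in\cC$ and $\gamma\in\Gal(k)$, the element $m(C,C')$ is fixed by $\hat\sigma$, and
\[
m(C,C'')=m(C,C')\,m(C',C''),\qquad\gamma(m(C,C'))=m(\gamma C,\gamma C').
\]
\end{lem}

\begin{proof}
A minimal gallery $C=C_0,\dots,C_r=C'$ crosses only the walls of the roots in $C\smallsetminus C'$, so it lies in $\cC$. Write $C_{j-1}\smallsetminus C_j=\{\beta_j\}$, and let $i_j$ be the label of $\beta_j$. Moving the torus factors to the left shows that
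\begin{equation}
\label{eq:gallery}
m(C,C')=n_{i_1}(a(\beta_1))\cdots n_{i_r}(a(\beta_r)).
\end{equation}
Each $i_j$ is $\hat\sigma$-fixed, which gives the first assertion. The last follows from \eqref{eq:gallery} and \eqref{eq:a-galois}.

By induction, it suffices to prove the remaining identity when $C'$ and $C''$ are adjacent. If $C''$ is farther from $C$ than $C'$ is, the identity follows from \eqref{eq:gallery}. Otherwise, \eqref{eq:gallery} gives $m(C,C')=m(C,C'')m(C'',C')$. Since $a(-\beta)=-a(\beta)$, we have $m(C'',C')=m(C',C'')\inv$, and the identity follows again.
\end{proof}

Let $\hat S=\Hom(X_*^\sigma,\Lambda^\times)$ be the maximal torus of $\hat H$, and let $\{x_b\}$ be the pinning of $\hat H$, indexed by the simple roots of $H$. For $C\in\cC$, the conorm is the map
\[
\nu_C\colon\hat S\longrightarrow\hat T,\qquad t\longmapsto\iota_C(t\circ N).
\]
It is injective on points, since $X_*^\sigma/NX_*$ is killed by $\ell$.

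Let $J$ be the reduced connected part of $\hat G^{\hat\sigma}$. Its root datum is described in \cite[\S\S2 and 4]{AL2} (see also \cite{ALRR}). The group $J$ is reductive, with maximal torus $T_J=(\hat T^{\hat\sigma})\conn$. Via $\iota_C$, the character group of $T_J$ is $X_*/\ker N$. The roots of $J$ correspond to the \emph{orthogonal} $\sigma$-orbits $\Xi\subset\Phi$. The root attached to $\Xi$ is the image of $\xi^\vee$ for any $\xi\in\Xi$, and its coroot is $\sum_{\xi\in\Xi}\xi$. Here we use the characteristic of $\Lambda$: a nonorthogonal orbit occurs only if $\ell=2$, and in characteristic $2$ the roots of $J$ are the nonmultipliable restricted roots.

Let $J_{b,C}$ be the root group of $J$ attached to $\Xi_b$ via $\iota_C$. We call a map $e\colon\Lambda\to J_{b,C}$ \emph{admissible} if it is the composition of $u\mapsto u^{q_b}$ with an isomorphism of algebraic groups.

\begin{lem}
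\label{lem:isogeny}
Let $C\in\cC$, and suppose that we are given an admissible map $e_b\colon\Lambda\to J_{b,C}$ for each simple root $b$ of $H$. There is a unique algebraic homomorphism $\hat H\to\hat G$ that extends $\nu_C$ and takes $x_b(u)$ to $e_b(u)$ for all $b$ and $u$. It is injective on points.
\end{lem}

\begin{proof}
We first show that $T_J$ and the groups $J_{b,C}$, as $b$ runs over all roots of $H$, generate a reductive group $J'$ with no other root groups. Let $\tilde J$ be the simply connected cover of the derived group of $J$. The cocharacter group of its maximal torus $\tilde T$ is the coroot lattice of $J$, which lies in $\Z\Phi$. Hence $a$ defines a linear form on $\Lie(\tilde T)$. Extend it to $\Lie(\tilde J)$ by zero on the root spaces.

The formulas for the adjoint action of a root group show that it fixes this form if and only if $a$ vanishes on the corresponding coroot. By the discussion after Lemma~\ref{lem:a}, this happens exactly for the orbits $\Xi_b$. The reduced connected stabilizer of the form contains $\tilde T$, so it is generated by $\tilde T$ and these root groups, and has no other roots \cite[Proposition 13.20]{Bor}. Its set of roots is symmetric, so it is reductive. Its image in $J$, multiplied by $T_J$, is $J'$.

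The map $\nu_C\colon\hat S\to T_J$ is an isogeny. By \eqref{eq:morphism}, it pulls back the root attached to $\Xi_b$ to $q_b$ times the root $b^\vee$ of $\hat H$. It also takes the coroot $b$ of $\hat H$ to $q_b$ times the coroot attached to $\Xi_b$. Each $q_b$ is a power of the characteristic of $\Lambda$. By the isogeny theorem \cite[Theorem 9.6.5]{Spr}, the map $\nu_C$ therefore extends to an isogeny $\hat H\to J'$ whose composition with each $x_b$ is admissible. After conjugating by an element of $T_J$, we may assume that these compositions are the $e_b$, and this determines the isogeny. Its kernel on points is central, so lies in $\hat S$, and so is trivial.
\end{proof}

Suppose that $C$ is adapted to the simple root $b$, and let $I_b\subseteq I$ be the set of labels of the roots in $O_b$. Define an admissible map by
\[
e_{b,C}(u)=
\begin{cases}
x_i(u^\ell)&\text{in case (i), where }I_b=\{i\},\\
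\prod_{i\in I_b}x_i(u)&\text{in case (ii)},\\
[x_i(u),x_j(1)]&\text{in case (iii), where }I_b=\{i,j\}.
\end{cases}
\]
In case (iii) the characteristic is $2$, so the commutator does not depend on the ordering of $i$ and $j$.

\begin{lem}
\label{lem:family}
There is a unique family of algebraic homomorphisms $\psi_C\colon\hat H\to\hat G$, for $C\in\cC$, such that
\begin{itemize}
\item $\psi_C$ extends $\nu_C$,
\item $\psi_C\circ x_b=e_{b,C}$ whenever $C$ is adapted to $b$, and
\item $\psi_C=\Int(m(C,C'))\circ\psi_{C'}$ for all $C,C'\in\cC$.
\end{itemize}
Moreover, $\gamma\circ\psi_C=\psi_{\gamma C}\circ\gamma$ for all $\gamma\in\Gal(k)$.
\end{lem}

\begin{proof}
We claim that
\begin{equation}
\label{eq:transport}
e_{b,C}=\Int(m(C,C'))\circ e_{b,C'}
\end{equation}
if $C$ and $C'$ are both adapted to $b$. Let $\alpha\in O_b$ have label $i$ for $C$ and label $i'$ for $C'$. The Tits element in \eqref{eq:m} conjugates $x_{i'}(u)$ to $x_i(u)$. The value of $\hat\alpha_i$ on the torus factor is
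\[
\prod_{\beta\in C\smallsetminus C'}a(\beta)^{\langle\beta,\alpha^\vee\rangle},
\]
and it suffices to show that this is $1$.

Since $\alpha$ is simple for both $C$ and $C'$, the reflection $s_\alpha$ permutes $C\smallsetminus C'$. All roots in this set are $\sigma$-fixed. If $\alpha$ is not $\sigma$-fixed, it follows that $\langle\beta,\alpha^\vee\rangle=0$ for each of them. If $\alpha$ is $\sigma$-fixed, then $a(\alpha)=0$, so $a(s_\alpha\beta)=a(\beta)$, and the factors indexed by $\beta$ and $s_\alpha\beta$ are inverse to each other. This proves the claim.

For arbitrary $C\in\cC$, define $e_{b,C}$ by \eqref{eq:transport}, with $C'$ adapted to $b$. Such a $C'$ exists by Lemma~\ref{lem:adapted}. By the claim and Lemma~\ref{lem:cocycle}, the result does not depend on $C'$, and \eqref{eq:transport} holds for all $C,C'\in\cC$. Since $m(C,C')$ normalizes $J$ and carries $\iota_{C'}$ to $\iota_C$, the map $e_{b,C}$ is admissible. Lemma~\ref{lem:isogeny} now gives the existence and uniqueness of the family.

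Finally, $\varepsilon(\gamma)^\ell=\varepsilon(\gamma)$, and $\varepsilon$ is trivial if $\ell=2$. Hence
\[
\gamma(e_{b,C}(u))=e_{\gamma b,\gamma C}(\varepsilon(\gamma)u)
\]
when $C$ is adapted to $b$. By Lemma~\ref{lem:cocycle}, the same holds for all $C$. The last assertion follows from the uniqueness in Lemma~\ref{lem:isogeny}.
\end{proof}

Fix $C\in\cC$, and define
\begin{equation}
\label{eq:psi}
\psi(h\rtimes\gamma)=\psi_C(h)\,m(C,\gamma C)\rtimes\gamma.
\end{equation}
By Lemma~\ref{lem:cocycle}, the map $\gamma\mapsto m(C,\gamma C)$ is a continuous cocycle. By Lemma~\ref{lem:family}, conjugation by $m(C,\gamma C)\rtimes\gamma$ takes $\psi_C(h)$ to $\psi_C(\gamma h)$. Thus $\psi\colon\cgp H\to\cgp G$ is an injective homomorphism.

\begin{rem}
\label{rem:choices}
Replacing $C$ by $C'$ conjugates $\psi$ by $m(C',C)$. Any two choices of $(B_H,S)$ are conjugate under $H(k\sep)$, and conjugation identifies all of the data that we have used. Thus the $\hat G$-conjugacy class of $\psi$ does not depend on these choices. The construction commutes with extension of $k$.
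\end{rem}

The next lemma will allow us to compute the image of a Frobenius element. Let $\hat U$ be the unipotent radical of $\hat B$.

\begin{lem}
\label{lem:principal}
Let $\lambda\in X_*(S)$ be fixed by $\Gal(k)$, with $\langle b,\lambda\rangle>0$ for all positive roots $b$ of $H$. Let $C$ be a positive system containing all roots that are positive on $\lambda$. Let $\hat M\subseteq\hat G$ be the standard Levi subgroup corresponding, via $\iota_C$, to the set $\Phi_M$ of roots that vanish on $\lambda$. Then $C\in\cC$, and for every $\gamma\in\Gal(k)$, the element $m(C,\gamma C)\rtimes\gamma$ is $\hat M$-conjugate to an element of $\hat U\rtimes\gamma$.
\end{lem}

\begin{proof}
The roots in $\Phi_0^+$ are positive on $\lambda$. Hence $\Phi_M\subseteq\Phi_1$, and the set $\cC_\lambda$ of positive systems as in the statement lies in $\cC$. The set $\cC_\lambda$ is $\Gal(k)$-stable and contains all minimal galleries between its members. The group $\hat M$, and its set of labels $I_M$, are the same for all $C\in\cC_\lambda$.

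For $\alpha\in\Phi_M$, let $d_\alpha\in\{1,2,3\}$ be the squared length of $\alpha^\vee$, normalized to be $1$ on the short coroots in each component of $\Phi_M$. No $d_\alpha$ equals $\ell$. Otherwise, $\Phi_M$ would contain a root string of length $\ell+1$, and the homomorphism $a$ would vanish at one of its members.

We work in the Lie algebra of the adjoint group of $\hat M$. The map $\alpha^\vee\mapsto d_\alpha\alpha$ extends linearly to $\Z\Phi_M^\vee$. So for $C\in\cC_\lambda$ there is a unique element $h_C$ of the Cartan subalgebra on which each root $\iota_C(\alpha^\vee)$ takes the value $d_\alpha a(\alpha)$. All of these values are nonzero. Let $E_i$ and $F_i$ be the tangent vectors to $x_i$ and $y_i$, and put $F=\sum_{i\in I_M}d_iF_i$. Let $\hat U_M^-$ be the subgroup generated by the negative root groups of $\hat M$. By induction on height, there is a unique $\kappa_C\in\hat U_M^-$ such that
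\[
\Ad(\kappa_C)h_C=h_C+F,
\]
and the stabilizer of $h_C$ in $\hat U_M^-$ is trivial. By \eqref{eq:a-galois}, we have $\gamma(h_C)=\varepsilon(\gamma)\inv h_{\gamma C}$. Also $\gamma(F)=\varepsilon(\gamma)\inv F$. Therefore $\gamma(\kappa_C)=\kappa_{\gamma C}$.

Suppose that $C,C'\in\cC_\lambda$ and $C\smallsetminus C'=\{\beta\}$. Let $i$ be the label of $\beta$, and put $u=a(\beta)$. Then $h_{C'}=s_ih_C=h_C-d_iu[E_i,F_i]$, and $\hat\alpha_i(h_{C'})=-d_iu$. Since $x_i(u)$ fixes $F_j$ for $j\ne i$, we find that
\[
\Ad(x_i(u))(h_{C'}+F)=h_{C'}+d_iu^2E_i+F+d_i\bigl(u[E_i,F_i]-u^2E_i\bigr)=h_C+F.
\]
Thus $g=\kappa_C\inv x_i(u)\kappa_{C'}$ takes $h_{C'}$ to $h_C$. It lies in the parabolic subgroup of $\hat M$ generated by $\hat T$, $\hat U_M^-$, and the image of $x_i$. The Levi components of $\kappa_C$ and $\kappa_{C'}$ in this subgroup are $y_i(u\inv)$ and $y_i(-u\inv)$, so that of $g$ is $n_i(u)$. But $n_i(u)$ also takes $h_{C'}$ to $h_C$. Hence $g\,n_i(u)\inv$ is an element of $\hat U_M^-$ fixing $h_C$, and so
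\[
m(C,C')=n_i(u)=\kappa_C\inv x_i(u)\,\kappa_{C'}.
\]
Multiplying along a gallery gives $m(C,\gamma C)\in\kappa_C\inv\,\hat U\,\gamma(\kappa_C)$, as desired.
\end{proof}

\section{Proofs of Theorems}
\label{sec:proofs}

We first recall the Satake isomorphism. Let $k$ be a local field as in \S\ref{sec:intro}, with uniformizer $\varpi$, and let $G$ be reductive over $\cO$. Let $X_G=G(k)/G(\cO)$, with base point $o$, and regard elements of $\cH(G)$ as functions on $X_G$. Choose a Borel subgroup $T_0U_0$ over $\cO$. Each $x\in X_G$ lies in $U_0(k)\mu(\varpi)o$ for a unique $\mu=\mu(x)\in X_*(T_0)^{\Fr}\subseteq X^*(\hat T)$. By \cite[\S7]{TV} or \cite{Zhu}, the map $f\mapsto\hat f$ identifies $\cH(G)\otimes\Lambda$ with the algebra of $\hat G$-invariant regular functions on $\hat G\rtimes\Fr$. Such functions are determined by their restrictions to $\hat T\rtimes\Fr$, and
\begin{equation}
\label{eq:satake}
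\hat f(t\rtimes\Fr)=\sum_{x\in X_G}f(x)\,\mu(x)(t)\qquad(t\in\hat T).
\end{equation}
The usual square root of the modulus character is absorbed by the twist in the definition of $\cgp G$.

\begin{lem}
\label{lem:fixed}
If $\Gamma=\langle\sigma\rangle$ has order $\ell$ and its action is unramified, then $X_G^\sigma=X_H$.
\end{lem}

\begin{proof}
By Lang's theorem, $X_H$ is the set of Galois-fixed points of its analogue over any finite unramified extension. So we may assume that $S$ and $T$ are split over $\cO$. A generic cocharacter of $S$ defines a $\sigma$-stable Borel subgroup $TU$. It contracts $U^\sigma$ to the identity, so $U^\sigma$ is connected and lies in $H$.

A fixed point of $X_G$ has the form $\mu(\varpi)uo$ with $u\in U(k)$ and $\mu\in X_*^\sigma=X_*(S)$. The coset $uU(\cO)$ is $\sigma$-stable. Since $U(\cO)$ is a pro-$p$ group and $p\neq\ell$, this coset contains a $\sigma$-fixed element. Thus the point lies in $X_H$. The reverse inclusion is clear.
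\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
Suppose first that $\Gamma=\langle\sigma\rangle$ has order $\ell$, and define $\psi$ by \eqref{eq:psi}. Property (a) follows from the construction and Remark~\ref{rem:choices}.

For (b), choose $(B_H,S)$ over $\cO$, and let $A$ be the maximal split subtorus of $S$. Choose a generic $B_H$-dominant $\lambda\in X_*(A)$. It defines a $\sigma$-stable parabolic subgroup $P=MV$ of $G$, with $M=Z_G(A)$ and $P\cap H=B_H$. We may assume that $C$ is as in Lemma~\ref{lem:principal}. It suffices to compare the two functions at $t\rtimes\Fr$, for $t\in\hat S$.

Let $\pi_1(M)=X_*/\Z\Phi_M^\vee$. As $A$ is central in $M$, the group $X_*(A)$ embeds in $\pi_1(M)$. Extend $t|_{X_*(A)}$ to a homomorphism $z\colon\pi_1(M)\to\Lambda^\times$, and put $\chi=z\circ N$. Then $\chi$ is $\sigma$-invariant and agrees with $t^\ell$ on $X_*(A)$. The element $\hat\chi=\iota_C(\chi)$ is central in $\hat M$. We will show that both functions take the value $\hat f(\hat\chi\rtimes\Fr)$.

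Compose $\chi$ with the Kottwitz homomorphism $M(k)\to\pi_1(M)$ to obtain a character of $M(k)$ that is trivial on $M(\cO)$. Define a function $\phi$ on $X_G$ by $\phi(vg\,o)=\chi(g)$ for $v\in V(k)$ and $g\in M(k)$. Applying \eqref{eq:satake} to a Borel subgroup of $P$, we obtain
\[
\hat f(\hat\chi\rtimes\Fr)=\sum_{x\in X_G}f(x)\phi(x)
\]
for all $f\in\cH(G)$. This expression is multiplicative in $f$. It is also $\sigma$-invariant, because $\phi$ is. Write $Nf=\prod_j\sigma^jf$. Free $\sigma$-orbits contribute zero to the sum of a $\sigma$-invariant $\Lambda$-valued function, so Lemma~\ref{lem:fixed} gives
\begin{align*}
\hat f(\hat\chi\rtimes\Fr)^\ell
&=\sum_{x\in X_G}Nf(x)\,\phi(x)
=\sum_{x\in X_H}\br(f)(x)\,\phi(x)\\
&=\widehat{\br(f)}(t^\ell\rtimes\Fr)
=\widehat{\br(f)}(t\rtimes\Fr)^\ell.
\end{align*}
The last two equalities follow from \eqref{eq:satake} for $H$ and the fact that $\br(f)$ takes values in $\Fl$. Thus $\widehat{\br(f)}(t\rtimes\Fr)=\hat f(\hat\chi\rtimes\Fr)$.

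Now put $\vartheta=m(C,\Fr\,C)\rtimes\Fr$, so that $\psi(t\rtimes\Fr)=\iota_C(t\circ N)\,\vartheta$. Via $\iota_C$, the action of $\vartheta$ on $\hat T$ corresponds to that of $\Fr$ on $\Hom(X_*,\Lambda^\times)$. The group of coinvariants is $\Hom(X_*^{\Fr},\Lambda^\times)$. For $\mu\in X_*^{\Fr}$, we have $N\mu\in X_*(A)$, and so $\chi(\mu)=t(N\mu)$. Hence $\psi(t\rtimes\Fr)$ is $\hat T$-conjugate to $\hat\chi\vartheta$. Since $\hat\chi$ is central in $\hat M$, Lemma~\ref{lem:principal} shows that $\hat\chi\vartheta$ is conjugate to $\hat\chi u\rtimes\Fr$ for some $u\in\hat U$. The sum of the positive coroots of $\hat G$ is a $\Fr$-fixed cocharacter that contracts $u$ to $1$. Therefore $\hat f(\psi(t\rtimes\Fr))=\hat f(\hat\chi\rtimes\Fr)$, which proves (b).

For a general $\ell$-group, we use induction on its order, taking $\psi$ to be the identity if $\Gamma$ is trivial. Choose a central subgroup $\Gamma_0$ of order $\ell$, and put $H_0=(G^{\Gamma_0})\conn$. Then $H=(H_0^{\Gamma/\Gamma_0})\conn$. Let $\psi$ be the composition $\cgp H\to\cgp H_0\to\cgp G$. If $\Gamma$ preserves $(B,T)$, then $\Gamma/\Gamma_0$ preserves $(B\cap H_0,(T^{\Gamma_0})\conn)$, and (a) follows from the transitivity of norms. The map $\br$ for $\Gamma_0$ is $\Gamma$-equivariant, and it is multiplicative by the case already treated. Hence the map $\br$ for $\Gamma$ is the composition of those for $\Gamma_0$ and $\Gamma/\Gamma_0$, and (b) follows.
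\end{proof}

We now let $k$ be a number field, and write $\cH^\Sigma(G)=\bigotimes_{v\notin\Sigma}\cH(G_{k_v})$. A family $s$ defines a character $\omega_s\colon\cH^\Sigma(G)\to\Lambda$.

\begin{rem}
\label{rem:level}
The cohomology $H^*(Y_G(K),\Fl)$ is finite-dimensional \cite{BS}. So $s$ occurs at level $K$ if and only if $\omega_s$ vanishes on the annihilator of this cohomology. By the Hochschild--Serre spectral sequence, $s$ continues to occur if $K_\Sigma$ is replaced by an open normal subgroup, and hence by an open subnormal one. Every sufficiently small open subgroup of $K_\Sigma$ is subnormal, since $K_\Sigma$ has a pronilpotent open normal subgroup. Thus a cohomological family occurs at all sufficiently small levels. For the same reason, it remains cohomological when $\Sigma$ is enlarged.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We may assume that $\Gamma=\langle\sigma\rangle$ has order $\ell$. Choose $K_\infty$ to be the group of fixed points of a Cartan involution commuting with $\sigma$, and put $D=G(k\otimes\R)/K_\infty$. By the Cartan decomposition, $D^\sigma$ is the analogous space for $H$. Choose a $\sigma$-stable $K_\Sigma$ so small that its $\sigma$-fixed elements lie in $H$ at each place of $\Sigma$, and that $s$ occurs at level $U=K\cap H(\A_f)$. Write $Y=Y_G(K)$ and $Y_H=Y_H(U)$. All cohomology will have coefficients in $\Fl$.

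We claim that $Y_H$ is a union of components of $Y^\sigma$. The group $G(k)$ acts freely on $\tilde Y=D\times G(\A_f)/K$, with quotient $Y$. Suppose that $g\in G(k)$ takes one point of $\tilde Y_H=D^\sigma\times H(\A_f)/U$ to another. Then $\sigma(g)=g$ by freeness, and our choice of $K_\Sigma$ forces $g\in H(k)$. Thus $Y_H$ embeds in $Y^\sigma$. Since $\tilde Y\to Y$ is a covering, $\tilde Y^\sigma$ is open and closed in the preimage of the manifold $Y^\sigma$. Also, $\tilde Y_H$ is open and closed in $\tilde Y^\sigma$. The claim follows.

By the localization theorem of Smith theory, restriction from $Y$ to $Y^\sigma$ is an isomorphism on $\Gamma$-equivariant cohomology in degrees $j>\dim Y$. In such degrees, we therefore have a surjection
\begin{equation}
\label{eq:restriction}
H^j_\Gamma(Y)\longrightarrow H^j_\Gamma(Y_H)\cong H^*(Y_H).
\end{equation}

We next compare the Hecke actions. Let $K^\Sigma$ and $U^\Sigma$ be the parts of $K$ and $U$ away from $\Sigma$, and put $X_G^\Sigma=G(\A_f^\Sigma)/K^\Sigma$. Give $G(\A_f)$ the discrete topology, and let $Z=G(k)\backslash(D\times G(\A_f)/K_\Sigma)$. This is a covering of $Y$ with group $K^\Sigma$. Define $X_H^\Sigma$ and $Z_H$ similarly. Let $P_\bullet$ be a free resolution of $\Fl$ over $\Fl[\Gamma]$. The group $G(\A_f^\Sigma)\rtimes\Gamma$ acts on the complex $\mathbf C(Z)=\Hom(P_\bullet,C^*(Z))$, where $C^*$ denotes singular cochains. The invariants of $K^\Sigma\rtimes\Gamma$ compute $H^*_\Gamma(Y)$. A $\sigma$-invariant element $f'\in\cH^\Sigma(G)$ acts on these invariants by
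\[
c\longmapsto\sum_{x\in X_G^\Sigma}f'(x)\,xc.
\]
This action is compatible with the spectral sequence $H^*(\Gamma,H^*(Y))\Rightarrow H^*_\Gamma(Y)$.

Restrict this sum to $Z_H$, for a cocycle $c$ of degree $j>\dim Y$, and group the terms into orbits under $\mathbf U=U^\Sigma\times\Gamma$. If $x\notin X_H^\Sigma$, then its stabilizer $\mathbf U_x$ meets $\Gamma$ trivially, by Lemma~\ref{lem:fixed}. So $\mathbf U_x$ acts freely on $Z_H$, and $\mathbf C(Z_H)^{\mathbf U_x}$ computes the cohomology of the manifold $Z_H/\mathbf U_x$. This vanishes in degree $j$. The contribution of the orbit of $x$ is a transfer from that complex, and is therefore a coboundary. Thus \eqref{eq:restriction} intertwines $f'$ with its restriction to $X_H^\Sigma$.

For $f\in\cH^\Sigma(G)$, put $Nf=\prod_i\sigma^if$, and let $\br(f)$ be the restriction of $Nf$ to $X_H^\Sigma$. The map $\br$ is additive: by commutativity, $N(f_1+f_2)-Nf_1-Nf_2$ has the form $\sum_i\sigma^if_3$, which vanishes on $X_H^\Sigma$. So $\br$ is the tensor product of the local maps. By Theorem~\ref{thm:dual}(b), we have $\omega_s\circ\br=\omega_{\psi(s)}$.

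Suppose that $f$ annihilates $H^*(Y)$. Then so does $Nf$, and so $Nf$ acts nilpotently on $H^j_\Gamma(Y)$. By \eqref{eq:restriction}, the element $\br(f)$ acts nilpotently on $H^*(Y_H)$. Hence $\omega_{\psi(s)}(f)=\omega_s(\br(f))=0$. By Remark~\ref{rem:level}, the family $\psi(s)$ is cohomological.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
In this proof, $\Sigma$ denotes a finite set of rational primes, as well as the set of places above them. Consider the following property of a number field $F$.
\begin{itemize}
\item[($*$)] There is a finite set $\Sigma_F$ such that, for every $n$, every $\Sigma\supseteq\Sigma_F$, and every cohomological family $(s_v)_{v\notin\Sigma}$ for $\GL_n$ over $F$, there is a representation as in the theorem that is unramified and matches $s_v$ at \emph{every} $v\notin\Sigma$.
\end{itemize}
Totally real and CM fields have this property, by \cite[Corollary 5.4.3]{Sch}. (Other normalizations of the Hecke polynomial or of Frobenius change the representation by a dual or a cyclotomic twist.) It suffices to show that if $F$ has property ($*$), then so does $E=F(\theta)$, where $\theta^\ell\in F^\times$.

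Let $d=[E:F]$, and let $G\cong\GL_{nd}$ be the group of $F$-linear automorphisms of $E^n$. Let $\sigma$ be conjugation by multiplication by $\theta$. Then $\sigma^\ell=1$ and $H=\Res_{E/F}\GL_n$. Choose $\Sigma_E\supseteq\Sigma_F\cup\{\ell\}$ so that, away from $\Sigma_E$, the element $\theta$ is a unit and generates $\cO_E$ as an \'etale $\cO_F$-algebra. Let $s$ be a cohomological family for $\GL_n$ over $E$, defined outside $\Sigma\supseteq\Sigma_E$. We may regard it as a cohomological family for $H$ over $F$.

The group $\hat H$ is a product of $d$ copies of $\GL_n$. As in \S\ref{sec:intro}, we identify $\cgp H$ with the usual $L$-group, in which $\Gal(F)$ permutes the copies. Since $\sigma$ is inner, the conorm is the $\ell$th power map. A comparison of weights shows that the standard representation of $\hat G$ pulls back under $\psi$ to the direct sum of the Frobenius twists of the standard representations of the $d$ copies. The group $\Gal(F)$ permutes the summands transitively. By Schur's lemma, the stabilizer $\Gal(E)$ of one summand acts on it by a character $\eta$. This character is unramified outside $\Sigma_E$, by \eqref{eq:psi}. So the pullback to $\cgp H$ is an induced representation.

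Put $A_w=\eta(\Fr_w)s_w^{(\ell)}$, where $s_w^{(\ell)}$ is obtained by raising the entries of $s_w$ to the $\ell$th power. Let $\chi\colon\Gal(E)\to\Lambda^\times$ be a continuous character of odd order. We may multiply an eigenclass of small enough level by the composition of the determinant with an idele class character of odd order. Hence, after adding to $\Sigma$ the primes above which $\chi$ ramifies, we obtain a cohomological family in which $A_w$ is replaced by $\chi(\Fr_w)A_w$. By Theorem~\ref{thm:global} and ($*$), there is a continuous semisimple representation $R_\chi$ of $\Gal(F)$ such that
\begin{equation}
\label{eq:induced}
\det\bigl(X-R_\chi(\Fr_v)\bigr)=\prod_{w\mid v}\det\bigl(X^{f_w}-\chi(\Fr_w)A_w\bigr)
\end{equation}
for all $v$ outside the enlarged set. Here $f_w$ is the residue degree of $w$ over $v$.

Let $\Delta$ be the intersection of $\ker R_1$ with all of the conjugates of $\Gal(E)$. This is an open normal subgroup of $\Gal(F)$, whose fixed field is unramified outside $\Sigma$. Let $m$ be its index. Each $f_w$ divides $m$, and by \eqref{eq:induced} for $\chi=1$, the eigenvalues of each $A_w$ are $m$th roots of unity.

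Let $Q$ be a finite set of rational primes, disjoint from $\Sigma$, at least one of which splits completely in the fixed field of $\Delta$. For the places $w$ of $E$ above $Q$, choose distinct primes $r_w\nmid2\ell m$. By the Grunwald--Wang theorem \cite[Chapter X]{AT}, there is a character $\chi$ of odd order, unramified at all such $w$, for which $\chi(\Fr_w)$ has order $r_w$.

If $\Fr_v\in\Delta$, then for each $w\mid v$ we have $f_w=1$, and all eigenvalues of $A_w$ equal $1$. By \eqref{eq:induced} and the Chebotarev density theorem, $R_\chi$ and $(\Ind_E^F\chi)^{\oplus n}$ thus have the same characteristic polynomials on $\Delta$. Both restrictions to $\Delta$ are semisimple, the first by Clifford's theorem. So they are isomorphic, by the Brauer--Nesbitt theorem. The $d$ conjugates of $\chi$ are distinct on $\Delta$, as one sees by evaluating at a Frobenius element above the split prime in $Q$. Hence $R_\chi$ is induced from the representation of $\Gal(E)$ on its $\chi|_\Delta$-isotypic subspace. In other words,
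\[
R_\chi\cong\Ind_E^F(\rho_Q\otimes\chi)
\]
for some $n$-dimensional representation $\rho_Q$ of the finite group $\Gal(E)/\Delta$. For $v$ above $Q$, we obtain
\[
\prod_{w\mid v}\det\bigl(X^{f_w}-\chi(\Fr_w)\rho_Q(\Fr_w)\bigr)
=\prod_{w\mid v}\det\bigl(X^{f_w}-\chi(\Fr_w)A_w\bigr).
\]
On either side, every root of the factor indexed by $w$ is a root of unity whose order is divisible by $r_w$ and divides $m^2r_w$. The two sides therefore agree factor by factor. So $\rho_Q(\Fr_w)$ and $A_w$ have the same characteristic polynomial for every $w$ above $Q$.

The group $\Gal(E)/\Delta$ does not depend on $Q$, and it has only finitely many semisimple representations of dimension $n$. Letting $Q$ increase, we find one that matches $A_w$ for all $w\notin\Sigma$. Twist it by $\eta\inv$, and apply the inverse of the Frobenius automorphism of $\Lambda$ to its matrix entries. The result is unramified and matches $s_w$ at all $w\notin\Sigma$. Thus $E$ has property ($*$).
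\end{proof}

\begin{rem}
Scholze's theorem relies on the endoscopic classification for quasisplit symplectic and unitary groups, except in the cases described in \cite[Remark 5.4.6]{Sch}. Theorem~\ref{thm:galois} depends on that classification in the same way, through $F_0$. Theorems~\ref{thm:dual} and~\ref{thm:global} do not use it. Our argument works only modulo $\ell$, and does not produce $\ell$-adic representations.
\end{rem}

\section{Remarks on $L$-groups}
\label{sec:remarks}

Let $2\rho_G\in X_*(\hat T)$ be the sum of the positive roots of $G$. If $\varepsilon$ has a continuous square root with values in $\Lambda^\times$, then
\[
g\rtimes\gamma\longmapsto g\cdot2\rho_G\bigl(\varepsilon^{1/2}(\gamma)\bigr)\rtimes\gamma
\]
is an isomorphism from $\cgp G$ to the usual $L$-group. This applies if $\ell=2$, if $k$ contains the $\ell$th roots of unity, or if $k$ is a nonarchimedean local field of residual characteristic different from $\ell$. If $\rho_G$ lies in $X_*(\hat T)$, we can use $\rho_G(\varepsilon(\gamma))$ instead, over any field.

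For example, suppose that $G$ is simply connected of type $E_6$. The cases left open in \cite{TV} are those in which $H$ has type $C_4$ or $A_1A_5$, with $\ell=2$, or type $A_2^3$, with $\ell=3$. In the last case, both $\rho_G$ and $\rho_H$ lie in the respective root lattices. So in all three cases, Theorem~\ref{thm:dual} gives a homomorphism between the usual $L$-groups.

In general there is no such homomorphism. Take $k=\Q$, $\ell=3$, and $G=\mathrm{PGL}_2$, and let $\sigma$ be conjugation by an element of order $3$. Then $H$ is a one-dimensional torus, and complex conjugation acts on $\hat H$ by inversion. A homomorphism between the Galois forms of the usual $L$-groups, nontrivial on $\hat H$, would produce a noncentral element of order $2$ in $\SL_2(\Lambda)$. No such element exists.

Finally, it is essential that the dual groups have characteristic $\ell$. For the involution of $\GL_{2n}$ with fixed-point group $\mathrm{Sp}_{2n}$, an extension of the conorm is a $2n$-dimensional representation of $\mathrm{SO}_{2n+1}$ whose weights are the short roots. Such a representation exists only in characteristic $2$.

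\end{document}
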